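\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Ch}{\hat{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Harmonic measures of Fatou components]{The two-phase problem for Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{30D05, 37F10, 30C85.}

\begin{abstract}
We ask when the harmonic measures of two Fatou components can fail to be mutually singular. For a rational function we show that this happens only if the Julia set is a circle, with no assumption on the type, the connectivity or the boundaries of the components. For a transcendental meromorphic function the same holds for any two periodic components which are not both Baker domains. For a transcendental entire function one of the components must be multiply connected, and we show that this case occurs.
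\end{abstract}

\maketitle

\section{Introduction}

In this paper a {\it meromorphic function} $f$ is either rational of degree at least~2, or transcendental and meromorphic in $\C$. Its {\it Fatou set} $F(f)$ is the largest open set on which the iterates $f^n$, $n\in\N$, are defined and form a normal family, and its {\it Julia set} is $J(f)=\Ch\setminus F(f)$. If $U$ is a {\it Fatou component}, that is, a component of $F(f)$, then $U_n$ denotes the Fatou component containing $f^n(U)$. Either these components are all distinct, and $U$ is a {\it wandering domain}, or one of them is periodic. A periodic component is an (immediate) attracting basin, a parabolic basin, a {\it rotation domain} (a Siegel disc or Herman ring) or a Baker domain. Rational functions have neither wandering domains nor Baker domains. We refer to \cite{Ber93} and \cite{Mil} for these facts.

Each Fatou component $U$ has harmonic measures $\omega_U^z$, $z\in U$. These all have the same null sets, and we write $\omega_U$ when the point $z$ does not matter. The {\it two-phase problem} is to decide when the harmonic measures of two disjoint domains are mutually singular. Bishop, Carleson, Garnett and Jones \cite{BCGJ} proved that, for the two sides of a Jordan curve, this is so exactly when the tangent points of the curve form a set of length zero. General domains are treated in \cite{Bis91} and \cite{AMTV}.

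If $J(f)$ is a circle (we count lines as circles), then the two Fatou components have equivalent harmonic measures. Are there any other pairs of Fatou components whose harmonic measures are not mutually singular?

For rational functions the answer is known in special cases. Przytycki, Urba\'nski and Zdunik \cite{PUZ}, \cite{Zdu91} showed that the harmonic measure of a simply connected attracting basin is singular with respect to length, unless the boundary is analytic. The case when $J(f)$ is a Jordan curve was studied by Shub and Sullivan \cite{SS} and by Hamilton \cite{Ham95}, \cite{Ham96a}, by way of conjugacies between Blaschke products. Comparison with length cannot settle the general case, because a Siegel disc can have a smooth boundary~\cite{ABC}. Gao and Xu \cite{GX} have recently shown that a connected rational Julia set has dimension greater than~1, unless it is a circle or an arc of a circle, but this leaves room for a set of tangent points of positive length.

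Our first result applies to all meromorphic functions. It needs no hypothesis about singular values, connectivity or boundary regularity.

\begin{theorem}\label{Thm1}
Let $f$ be a meromorphic function and let $U$ and $V$ be Fatou components of $f$ such that $U_n\ne V_n$, for $n\ge0$. Suppose that some $U_n$ is an attracting basin, a parabolic basin or a rotation domain. Then $\omega_U$ and $\omega_V$ are mutually singular, unless $J(f)$ is a circle.
\end{theorem}

The condition $U_n\ne V_n$ is automatic for distinct periodic components. Pairs of Baker domains have to be left out, since Hamilton \cite{Ham96b} found transcendental meromorphic functions whose Julia sets are rectifiable Jordan curves but not circles.

For rational functions we can also deal with components whose orbits merge, and this gives a complete answer to the question. To do so, we have to compare two sides of the boundary of a single component, as in part~(b) below.

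\begin{theorem}\label{Thm2}
Let $f$ be a rational function of degree at least~$2$.
\begin{itemize}
\item[(a)] The harmonic measures of any two distinct Fatou components of $f$ are mutually singular, unless $J(f)$ is a circle.
\item[(b)] If $\psi$ is a conformal map of the unit disc $\D$ onto a Fatou component of $f$, then the radial limit function of $\psi$ is injective on a set of full measure, unless $J(f)$ is an arc of a circle.
\end{itemize}
\end{theorem}

For the basin of infinity of a polynomial, part~(b) follows from the theorem of Smirnov \cite{Smi} and Zdunik \cite{Zdu00} that the biaccessible points have harmonic measure zero, unless $J(f)$ is a segment. That stronger statement is false for rational functions, whose Julia sets can be Jordan arcs that do not lie in a circle.

For transcendental entire functions the answer is different.

\begin{theorem}\label{Thm3}\mbox{}
\begin{itemize}
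\item[(a)] Let $U$ and $V$ be distinct simply connected Fatou components of a transcendental entire function. Then at most one point of $\C$ is accessible from both $U$ and $V$. In particular, $\omega_U$ and $\omega_V$ are mutually singular.
\item[(b)] There is a transcendental entire function with two multiply connected wandering domains whose harmonic measures are not mutually singular.
\end{itemize}
\end{theorem}

Section~2 contains the results about boundary orbits that we need. Theorems~\ref{Thm1}, \ref{Thm2} and~\ref{Thm3} are then proved in Sections~3, 4 and~5.

\section{Harmonic measure and boundary orbits}

Boundaries are taken in $\Ch$. We write $\chi$ for spherical distance, $D(x,r)$ for a spherical disc and $\|m\|$ for the total variation of a measure $m$. `Quasi-everywhere' means `outside a polar set'.

An iterate $g=f^q$ is meromorphic outside a countable compact subset of $J(f)$, and it has the {\it blowing up property}: if an open set $N$ meets $J(f)$, then all but at most two points of $\Ch$ are of the form $g^n(z)$, with $z\in N$ and $n\in\N$. The set $J(f)$ is not polar (see \cite{Bro} and \cite{Sta}), so this property shows that no non-empty relatively open subset of $J(f)$ is polar.

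We use the following facts about a Fatou component $U$; see \cite{GM} and \cite{Ran}. The measure $\omega_U^z$ is the exit distribution of Brownian motion started at $z$, and it gives no mass to polar sets. If $\phi$ is a bounded Borel function on $\partial U$, then along almost every Brownian path the function $u(z)=\int\phi\,d\omega_U^z$ tends to the value of $\phi$ at the exit point. Hence
\begin{equation}\label{unique}
u \text{ determines } \phi \text{ almost everywhere},
\end{equation}
and
\begin{equation}\label{sup}
\sup_{z\in U}\omega_U^z(E)=1,\quad\text{whenever }\omega_U(E)>0.
\end{equation}
We extend the Green function $G_U(\cdot,a)$ by zero and take its upper semicontinuous regularisation. The resulting function vanishes quasi-everywhere outside $U$, and its Laplacian is $2\pi(\omega_U^a-\delta_a)$. By the minimum principle it cannot be harmonic near a point of $\partial U$, so
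\begin{equation}\label{supp}
\text{the support of }\omega_U\text{ is }\partial U.
\end{equation}
Finally, $f^n$ is continuous at all but countably many points of $\partial U$ and maps these points into $\partial U_n$. So, by the conformal invariance of Brownian motion,
\begin{equation}\label{push}
f^n_*\,\omega_U^z=\omega_{U_n}^{f^n(z)},\quad\text{for } z\in U,\ n\in\N.
\end{equation}

The first lemma was proved for escaping wandering domains of entire functions by Rippon and Stallard \cite[Theorem~1.1]{RS}, and extended in \cite{OS} and \cite{MRW}. We give their argument in the form that we need.

\begin{lemma}\label{wander}
Let $V$ be a wandering domain of a meromorphic function $f$ and let $b\in V$. Then $\chi(f^n(\zeta),f^n(b))\to0$ as $n\to\infty$, for $\omega_V$-almost every $\zeta$.
\end{lemma}

\begin{proof}
Put $b_n=f^n(b)$ and $D=D(x,2\delta)$, where $x\in\Ch$ and $\delta>0$ is small. Suppose that $b_n\in D(x,\delta)$. A path from $b_n$ which first leaves $V_n$ outside $\overline D$ must first leave $D$ at a point of $V_n$. So, by Harnack's inequality,
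\[
\omega_{V_n}^{b_n}(\Ch\setminus\overline D)\le\omega_D^{b_n}(V_n\cap\partial D)\le C\,\omega_D^x(V_n\cap\partial D),
\]
where $C$ is independent of $n$. The sets $V_n$ are disjoint, so the sum of these terms is at most $C$. On covering $\Ch$ by finitely many discs $D(x,\delta)$ and using \eqref{push}, we obtain
\[
\sum_{n}\omega_V^b(\{\zeta:\chi(f^n(\zeta),b_n)>3\delta\})<\infty.
\]
The result now follows from the Borel--Cantelli lemma.
\end{proof}

\begin{lemma}\label{locate}
Let $U$ and $V$ be distinct Fatou components and let $x\in\partial V$. Suppose that $c_k\in V$, $\delta_k\to0$ and $\liminf_{k\to\infty}\omega_V^{c_k}(D(x,\delta_k))>0$. Then $c_k\to x$.
\end{lemma}

\begin{proof}
Let $G$ be the Green function, with pole at $x$, of the complement of a closed disc in $U$. Then $G$ is positive and superharmonic near $\overline V$, so $G(c_k)\ge\int G\,d\omega_V^{c_k}\to\infty$.
\end{proof}

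In the rest of this section $g$ is an iterate of $f$, and $U$ is a Fatou component with $g(U)\subset U$. The ergodic theory of $g$ on $\partial U$ was developed by Doering and Ma\~n\'e \cite{DM}; see \cite{FJ} for multiply connected components of transcendental functions. We include proofs of the statements that we use, because we need to know the potential of the invariant measure. The argument for the next lemma is the usual one behind Lin's criterion for exactness (see \cite{Aar}).

\begin{lemma}\label{lin}
Let $m$ be a finite positive measure such that $m\ll\omega_U$.
\begin{itemize}
\item[(a)] If $U$ is the basin of an attracting fixed point $a$ of $g$, then $g^n_*m\to\|m\|\,\omega_U^a$ in norm.
\item[(b)] If $g^{n_k}(z)\to z$, for $z\in U$, then $g^{n_k}_*m\to m$ in norm.
\end{itemize}
\end{lemma}

\begin{proof}
Both statements are linear in $m$, if we read $\|m\|$ as $m(\partial U)$, and $g_*$ does not increase norms. So each of them holds on a closed subspace of $L^1(\omega_U)$. By \eqref{push} and Harnack's inequality, this subspace contains all the measures $\omega_U^z$. By \eqref{unique} and the Hahn--Banach theorem, it is the whole space.
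\end{proof}

Recall that $g$ is {\it conservative} if, for every Borel set $A\subset\partial U$, almost every point of $A$ returns to $A$ infinitely often. In this case any forward invariant set is invariant, up to a null set.

\begin{lemma}\label{inv}
Let $U$ be an attracting basin, a parabolic basin or a rotation domain. Let $P$ consist of the associated fixed point of $g$ or, if $U$ is a Herman ring, let $P$ be an invariant Jordan curve in $U$.
\begin{itemize}
\item[(a)] There is a subharmonic function $h_U\ge0$ on $\Ch\setminus P$, which is positive and harmonic in $U\setminus P$ and zero quasi-everywhere outside $U$, whose Riesz measure $\mu_U$ is invariant under $g$ and equivalent to $\omega_U$.
\item[(b)] The map $g$ is conservative with respect to $\omega_U$. It is ergodic, except that in the case of a Herman ring there are two ergodic components, namely the components of $\partial U$.
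\end{itemize}
\end{lemma}

\begin{proof}
{\it Part~(a).}\quad If $U$ is not parabolic, then we take the invariant probability measure $\lambda$ on $P$ and put $h_U=\int G_U(\cdot,z)\,d\lambda(z)$. Then $\mu_U=\int\omega_U^z\,d\lambda(z)$ is a probability measure with the required properties, by \eqref{push}.

Now suppose that $P=\{p\}$, where $p$ is a parabolic fixed point. By the flower theorem \cite[Section~10]{Mil}, there is a small disc $D$ centred at $p$, not containing $U$, such that the orbit of each point of $J(f)\cap\overline D$ other than $p$ leaves $\overline D$. Every orbit in $U$ enters a petal in $U\cap D$ on which $g$ is conjugate to $w\mapsto w+1$ on a right half-plane. So, by Harnack's inequality,
\begin{equation}\label{harnack}
v(g^n(z))/v(g^n(z'))\to1\ \text{ as }n\to\infty,\quad\text{for }z,z'\in U,
\end{equation}
uniformly over all positive harmonic functions $v$ on this petal.

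Fix $a\in U$ and put
\[
a_n=g^n(a),\quad G_n=G_U(\cdot,a_n)\quad\text{and}\quad M_n=\sup_{U\setminus D}G_n.
\]
We claim that each $x\ne p$ has a neighbourhood on which $G_n/M_n$ is uniformly bounded, for large $n$. This is clear if $x\notin\overline D$ or $x\notin\overline U$, and it follows from Harnack's inequality if $x\in U$. Otherwise there exists $k$ such that $g^k$ maps a neighbourhood $N$ of $x$ outside $\overline D$. Then, by Lindel\"of's principle and \eqref{harnack},
\[
G_n(z)\le G_{n+k}(g^k(z))\le M_{n+k}\le 2M_n,\quad\text{for }z\in N\cap U,
\]
when $n$ is large. This proves the claim.

It follows that a subsequence of $G_n/M_n$ converges in $L^1_{\rm loc}(\Ch\setminus\{p\})$ to a locally bounded subharmonic function $h\ge0$, and $h\not\equiv0$ by Hartogs' lemma; see \cite[Theorem~4.1.9]{Hor}. By the Brelot--Cartan theorem, $h=0$ quasi-everywhere outside $U$. Hence $h$ is positive and harmonic in $U$. Its Riesz measure $\mu$ has no atoms and is the weak limit on $\Ch\setminus\{p\}$ of $\omega_U^{a_n}/M_n$, along the subsequence.

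Let $\phi$ be continuous with compact support in $\Ch\setminus\{p\}$. Then $\phi\circ g$ is bounded, vanishes near $p$ and is continuous outside a countable set. So, by \eqref{push} and \eqref{harnack},
\[
\int\phi\circ g\,d\mu=\lim\frac1{M_n}\int\phi\,d\omega_U^{a_{n+1}}=\int\phi\,d\mu,
\]
and $\mu$ is invariant.

A Brownian path from $a_n$ meets a fixed small disc about $a$, before it leaves $U$, with probability at least a constant multiple of $G_n(a)$. Hence $\omega_U^{a_n}\ge c\,G_n(a)\,\omega_U^a$, for some $c>0$ and large $n$. Thus $\mu\ge c\,h(a)\,\omega_U^a$, so $\omega_U\ll\mu$.

To show that $\mu\ll\omega_U$, we choose coordinates in which $p=\infty$ and take a smooth function $\eta$ with compact support in $\C$. Then
\[
\Delta(\eta h)=2\pi\eta\mu+Q,\quad\text{where } Q=2\nabla\eta\cdot\nabla h+h\Delta\eta.
\]
Since $h$ is locally bounded and subharmonic, we have $Q\in L^2$. Also, $Q=0$ almost everywhere outside $U$, because $\nabla h=0$ almost everywhere on $\{h=0\}$. The function
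\[
v(x)=2\pi\eta(x)h(x)+\int_UG_U(x,z)Q(z)\,dA(z),
\]
where $dA$ denotes area, is therefore bounded and harmonic in $U$. It tends to~0 quasi-everywhere on $\partial U$ and vanishes quasi-everywhere outside $U$. By the extended maximum principle, $v=0$ almost everywhere, and on taking the Laplacian we obtain
\[
2\pi\eta\mu=-\int_U\omega_U^z\,Q(z)\,dA(z).
\]
Since $\eta$ is arbitrary, $\mu\ll\omega_U$, so we can take $h_U=h$.

{\it Part~(b).}\quad If $U$ is not parabolic, then $g$ is conservative because $\mu_U$ is finite. If $U$ is parabolic, then almost every orbit meets $\partial U\setminus D$, which has finite $\mu_U$-measure, so $g$ is conservative by Maharam's recurrence theorem \cite[Theorem~1.1.7]{Aar}.

By \eqref{push} and \eqref{unique}, a Borel set $A$ is invariant up to a null set if and only if $u(z)=\omega_U^z(A)$ satisfies $u\circ g=u$. A bounded harmonic function with this property is constant in an attracting basin, in a Siegel disc and, by \eqref{harnack}, in a parabolic basin. In a Herman ring these functions are the linear combinations of the harmonic measures of the two boundary components. So the statement about ergodicity follows from \eqref{unique}.
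\end{proof}

\section{Proof of Theorem~\ref{Thm1}}

We use the fact that a conservative ergodic map has at most one absolutely continuous $\sigma$-finite invariant measure, up to a constant factor \cite[Theorem~1.5.6]{Aar}. The idea of passing from an identity between invariant measures to one between their potentials appears in the characterisation of polynomials by Lopes~\cite{Lop}.

\begin{proof}[Proof of Theorem~\ref{Thm1}]
Suppose that $\omega_U$ and $\omega_V$ are not mutually singular. This means that there are points $a\in U$, $b\in V$ and a non-zero positive measure $m$ such that
\begin{equation}\label{common}
m\le\omega_U^a\quad\text{and}\quad m\le\omega_V^b.
\end{equation}
By \eqref{push}, the same is then true of $U_n$ and $V_n$, for each $n$. So we can assume that $U$ is invariant under an iterate $g$ of $f$ and is not a Baker domain.

First we show that $V$ is not a wandering domain. If it is, then the set
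\[
A=\{\zeta\in\partial U:\chi(g^n(\zeta),g^n(b))\to0\text{ as }n\to\infty\}
\]
has $\omega_U(A)>0$, by Lemma~\ref{wander} and \eqref{common}. Since $g$ is conservative, $A\cap g^{-k}(A)$ has positive measure for some $k\ge1$. For $\zeta$ in this set we have $\chi(g^n(\zeta),g^{n+k}(\zeta))\to0$. Almost every such $\zeta$ is a limit point of its own orbit and a point of continuity of $g^k$, so $g^k(\zeta)=\zeta$. This is impossible, because $g^k$ has only countably many fixed points.

Thus, after moving forwards again and changing the iterate $g$, we can assume that $U$ and $V$ are distinct and both invariant under $g$. Fix a Borel set $E$ such that
\[
\omega_V(E)>0\quad\text{and}\quad\omega_V|_E\ll\omega_U.
\]
Also, choose $S\subset\partial U$ such that $\omega_U$ is absolutely continuous with respect to $\omega_V$ on $S$, and singular with respect to $\omega_V$ off $S$. Then $\omega_U(S)>0$. By \eqref{push}, the measure $g_*(\omega_U|_S)$ is absolutely continuous with respect to both $\omega_U$ and $\omega_V$, so it is carried by $S$. Thus $S$ is forward invariant, up to a null set. By Lemma~\ref{inv} and \eqref{supp}, we deduce that
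\begin{equation}\label{ac}
\omega_U|_X\ll\omega_V\quad\text{and}\quad X\subset\partial V,
\end{equation}
where $X=\partial U$ or, in the case of a Herman ring, $X$ is a component of $\partial U$.

{\it Case 1: $U$ is an attracting basin.}\quad We can take $a$ to be the fixed point. Given $\eps>0$, we use \eqref{sup} to choose $z\in V$ with $\omega_V^z(E)>1-\eps$. By Lemma~\ref{lin}, applied to $\omega_V^z|_E$, and \eqref{push},
\[
\limsup_{n\to\infty}\|\omega_V^{g^n(z)}-\omega_U^a\|\le2\eps.
\]
So there are points $c_k\in V$ such that $\omega_V^{c_k}\to\omega_U^a$ in norm, and we can assume that $c_k\to c\in\Ch\setminus U$.

For finite points $x,y\in U\setminus\{a\}$, put $\ell(\zeta)=\log|(\zeta-x)/(\zeta-y)|$. This function is harmonic near $\Ch\setminus U$, so
\[
\ell(c)=\lim_{k\to\infty}\int\ell\,d\omega_V^{c_k}=\int\ell\,d\omega_U^a=\ell(a)+G_U(x,a)-G_U(y,a).
\]
On fixing $y$, we find that $G_U(\cdot,a)=-\log|M|$ in $U$, where $M$ is a M\"obius map with $M(a)=0$ and $M(c)=\infty$. Hence $U$ lies in the disc $D=\{|M|<1\}$ and $\partial U\cap D$ is polar. By \eqref{supp}, we have $U=D$.

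It follows that $g$ commutes with reflection in $\partial D$, so it maps $\Ch\setminus\overline D$ into itself, wherever it is defined. By the blowing up property, $J(f)=\partial D$.

{\it Case 2: $U$ is a parabolic basin.}\quad Let $p$ be the fixed point. By \eqref{ac}, it lies in the continuum $\overline V$, which does not meet $U$. So $p$ is a regular boundary point of $U$, and there exist $\delta_n\to0$ such that $\omega_U^{g^n(a)}(D(p,\delta_n))\to1$. By \eqref{common} and \eqref{push},
\[
\omega_V^{g^n(b)}(D(p,\delta_n))\ge(g^n_*m)(D(p,\delta_n))\to\|m\|>0.
\]
Thus $g^n(b)\to p$, by Lemma~\ref{locate}, so $V$ is also a parabolic basin of $p$.

We can now apply \eqref{ac} with the roles of $U$ and $V$ exchanged. Hence $\omega_U$ and $\omega_V$ are equivalent, and so $\mu_U=t\mu_V$, for some $t>0$. By Weyl's lemma,
\[
u=h_U-th_V
\]
is harmonic in $\Ch\setminus\{p\}$. It is positive in $U$, negative in $V$ and zero quasi-everywhere outside $U\cup V$. Since $u$ is continuous and no relatively open piece of $J(f)$ is polar, we have
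\[
U=\{u>0\}\quad\text{and}\quad V=\{u<0\}.
\]

Choose coordinates in which $p=\infty$ and write $u=\im\Phi$, where $\Phi$ is entire. The zero set of $u$ is a locally finite graph with no cycles and no endpoints, so it contains a simple curve $\Gamma$ which tends to $\infty$ in both directions. The connected sets $U$ and $V$ must lie on opposite sides of $\Gamma$. By the minimum principle, $u$ has no zeros off $\Gamma$. Hence $\Phi'\ne0$ on $\Gamma$, and $\Phi$ takes each real value at most once. By Picard's theorem $\Phi$ is a polynomial, and its degree must be~1. So $U$ and $V$ are complementary half-planes, and $J(f)$ is a circle.

{\it Case 3: $U$ is a rotation domain.}\quad We show that this case cannot occur. Take $n_k\to\infty$ such that $g^{n_k}$ tends to the identity in $U$.

Suppose first that $V$ is not a rotation domain, so $g^n$ tends to a constant $\beta$ in $V$. Choose $x\ne\beta$ in the support of $\omega_V|_E$ and, by \eqref{sup}, points $z_j\in V$ such that
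\[
\omega_V^{z_j}(E\cap D(x,1/j))>\tfrac12,\quad\text{for }j\in\N.
\]
By Lemma~\ref{lin} and \eqref{push}, if $k=k(j)$ is large enough, then $c_j=g^{n_k}(z_j)$ satisfies
\[
\omega_V^{c_j}(D(x,1/j))>\tfrac12\quad\text{and}\quad\chi(c_j,\beta)<1/j.
\]
This contradicts Lemma~\ref{locate}.

So $V$ is a rotation domain. The finite invariant measure $\mu_U|_X$ is ergodic and, by \eqref{ac}, it is absolutely continuous with respect to $\mu_V$. Therefore $\mu_U|_X=t\mu_V|_Y$, for some $t>0$ and some component $Y$ of $\partial V$, and $X=Y$ by \eqref{supp}. Thus $h_U-th_V$ is harmonic and non-constant in a connected neighbourhood $N$ of $X$. It vanishes in all Fatou components other than $U$ and $V$, so none of these meets $N$. By the blowing up property, $F(f)=U\cup V$, and hence $g^{-1}(U)=U$. This is impossible, because $g$ is injective on $U$.
\end{proof}

{\it Remarks}

1. If $U$ and $V$ are wandering domains whose harmonic measures are not mutually singular, then Lemma~\ref{wander} shows that $\chi(f^n(a),f^n(b))\to0$, for $a\in U$ and $b\in V$. Theorem~\ref{Thm3} part~(b) shows that such pairs exist.

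2. We have not been able to remove the hypothesis that $U_n\ne V_n$ for transcendental functions with poles. The argument in the next section uses the fact that a rational function has finite degree.

\section{Proof of Theorem~\ref{Thm2}}

Let $f$ be rational, and let $W$ be a Fatou component which is invariant under an iterate $g$ and is either simply connected or a Herman ring. We can assume that $\infty\in W$. Let $\phi$ be a conformal map onto $W$ from $\D$ or from a round annulus, so $\phi$ is bounded near the boundary, and put $B=\phi^{-1}\circ g\circ\phi$. With a suitable choice of $\phi$, the map $B$ is an irrational rotation or a finite Blaschke product of degree at least~2.

We denote radial limits by $\phi^*$ and arc length by $\lambda$. We use the following classical facts, which can be found in \cite[Chapters~1 and~2]{Pom}.
\begin{itemize}
\item Each value of $\phi^*$ is taken on a null set, and only countably many values are taken three or more times.
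\item If a path in $W$ ends at a boundary point $x$, then its preimage under $\phi$ ends at a point $\theta$ with $\phi^*(\theta)=x$.
\item Each boundary point $\theta$ is the centre of circular crosscuts, with radii tending to~0, whose images under $\phi$ have lengths tending to~0.
\end{itemize}
We also note that
\begin{equation}\label{crit}
\text{if }\theta\ne\theta',\ B(\theta)=B(\theta')\text{ and }\phi^*(\theta)=\phi^*(\theta')=x,\text{ then }g'(x)=0.
\end{equation}
Indeed, the end of the radius at $B(\theta)$ has disjoint lifts under $B$, ending non-tangentially at $\theta$ and $\theta'$. These give two disjoint paths ending at $x$ which have the same image under $g$.

The main step is the following lemma. Its proof uses magnification at a density point, a method familiar from Mostow rigidity and from \cite{SS}.

\begin{lemma}\label{sides}
The function $\phi^*$ is injective on a set of full measure, unless $J(f)$ is an arc of a circle.
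\end{lemma}

\begin{proof}
We discard the null set on which $\phi^*$ is undefined or has a value that is taken three or more times. Let $T$ be the Borel set of those remaining points $\theta$ for which there is a second point $\sigma(\theta)$ with the same radial limit. Then $\sigma$ is a Borel involution of $T$. Choose a $\sigma$-invariant set $S\subset T$ such that $\lambda|_T$ and its image under $\sigma$ are equivalent on $S$ and mutually singular on $T\setminus S$.

If $\lambda(S)=0$, then there is a set of full measure which contains at most one point of each pair $\{\theta,\sigma(\theta)\}$, as required. So we suppose that $\lambda(S)>0$. By \eqref{crit}, and because $B$ is a local diffeomorphism on the boundary,
\begin{equation}\label{commute}
\sigma\circ B=B\circ\sigma
\end{equation}
almost everywhere on $S$, and $S$ is forward invariant up to a null set.

Suppose that $B$ is a rotation. The points $\theta$ and $\sigma(\theta)$ lie on the same circle, since the two boundary components of a Herman ring are disjoint. By \eqref{commute} and ergodicity, $\sigma(\theta)=c\theta$ almost everywhere on one boundary circle, where $|c|=1$ and $c\ne1$. By the Riesz uniqueness theorem, $\phi(cw)\equiv\phi(w)$, which is impossible.

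So $W$ is an attracting or parabolic basin. Then $\D$ is a basin of the same type for $B$, and $J(B)=\partial\D$; see \cite{DM}. By Lemma~\ref{inv}, applied to $B$, the measure $\lambda$ is conservative and ergodic, so $S$ has full measure. Let $j$ be the Jacobian of $\sigma$, so $\lambda(\sigma(A))=\int_Aj\,d\lambda$, for $A\subset S$. By \eqref{commute}, for almost every $\theta$,
\begin{equation}\label{chain}
j(B^n(\theta))\,|(B^n)'(\theta)|=|(B^n)'(\sigma(\theta))|\,j(\theta),\quad\text{for }n\in\N.
\end{equation}

The images of the radii at $\theta$ and $\sigma(\theta)$ form a Jordan curve. Two distinct curves of this kind meet only at $\phi(0)$, so they cannot cross there. Hence the chords joining $\theta$ to $\sigma(\theta)$ do not cross. Each chord separates two points of a fixed countable dense subset of $\partial\D$, and the chords which separate a given pair of points are nested. So there is a set $S_0\subset S$ of positive measure on which $\sigma$ is decreasing.

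From now on we use the angle $t=-i\log w$ as a local coordinate near $\partial\D$. By Lebesgue's theorem on monotonic functions, $\sigma|_{S_0}$ has derivative $-j$ almost everywhere on $S_0$. The closure $K$ of the critical orbits of $B$ meets $\partial\D$ in at most one point. So, for large $C$, the set
\[
Y=\{\theta\in S_0: 1/C\le j(\theta)\le C,\ \operatorname{dist}(\{\theta,\sigma(\theta)\},K)\ge1/C\}
\]
has positive measure. We can therefore choose a density point $\theta_0$ of $S_0$ at which $\sigma|_{S_0}$ has derivative $-j(\theta_0)\ne0$, along whose orbit \eqref{commute} and \eqref{chain} hold, and such that $\theta_k=B^{n_k}(\theta_0)\in Y$, for some sequence $n_k\to\infty$. We can assume that $\theta_k\to\theta_\infty$ and $\sigma(\theta_k)\to\tilde\theta_\infty$.

Let $\beta_k$ and $\tilde\beta_k$ be the branches of $B^{-n_k}$ that take $\theta_k$ to $\theta_0$ and $\sigma(\theta_k)$ to $\sigma(\theta_0)$, respectively. They are univalent on fixed discs about $\theta_\infty$ and $\tilde\theta_\infty$. Since $\theta_0\in J(B)$, we have $s_k=\beta_k'(\theta_k)\to0$, and $\tilde\beta_k'(\sigma(\theta_k))$ is comparable to $s_k$, by \eqref{chain}. By Koebe's distortion theorem, we can assume that
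\[
\frac{\beta_k-\theta_0}{s_k}\to\Phi\quad\text{and}\quad\frac{\tilde\beta_k-\sigma(\theta_0)}{s_k}\to\Psi,
\]
where $\Phi$ and $\Psi$ are univalent, real and increasing for real $t$, and vanish at $\theta_\infty$ and $\tilde\theta_\infty$, respectively. By the choice of $\theta_0$,
\[
\frac{\sigma\circ\beta_k-\sigma(\theta_0)}{s_k}\to-j(\theta_0)\Phi
\]
in measure on a small arc $I$ about $\theta_\infty$. But $\sigma=B^{n_k}\circ\sigma\circ\beta_k$ almost everywhere on $I$, by \eqref{commute}. So, if $I$ is small enough, then
\[
\sigma=\tau\ \text{ almost everywhere on }I,\quad\text{where }\tau=\Psi^{-1}\circ(-j(\theta_0)\Phi).
\]

The map $\tau$ is analytic and reverses the orientation of $I$, so near $I$ it maps the outside of $\D$ to the inside. The bounded analytic functions $\phi$ and $\phi\circ\tau$ are defined on opposite sides of $I$, and they have the same non-tangential limits almost everywhere on $I$. By Morera's theorem, they are analytic continuations of each other. Hence some point of $J(f)$ has a neighbourhood which lies in $W$, apart from an analytic arc.

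By the blowing up property, $F(f)=W$. Also, a rational Julia set which has a non-empty relatively open subset contained in a smooth curve must lie in a circle; this result goes back to Fatou, and is proved in \cite{EvS}. Since $W$ is simply connected, $J(f)$ is an arc of this circle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm2}]
{\it Part~(a).}\quad Suppose that $U\ne V$ and that $\omega_U$ and $\omega_V$ are not mutually singular. In view of Theorem~\ref{Thm1}, it is enough to obtain a contradiction when $U_k=V_k=W$, say, for some $k$. We can assume that $W$ is invariant under an iterate $g$.

First we show that $W$ is finitely connected. The set $\partial U\cap\partial V$ has positive $\omega_U$-measure. It lies in a single component of $\partial U$, namely the boundary of the component of $\Ch\setminus U$ that contains $V$. So, by \eqref{push}, some component $X$ of $\partial W$ has $\omega_W(X)>0$. Now $g$ maps components of $\partial W$ into components of $\partial W$, and it is conservative, so $X$ belongs to a finite cycle of such components. If $W$ is not a Herman ring, then the union of this cycle has full measure, by ergodicity, so it is equal to $\partial W$, by \eqref{supp}.

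A finitely connected periodic component is simply connected or a Herman ring, so Lemma~\ref{sides} applies. Since $F(f)$ is not connected, $\phi^*$ is injective on a set $T_0$ of full measure.

For almost every Brownian path in $U$, or in $V$, the image under $\phi^{-1}\circ f^k$ ends at a point of $T_0$. Since $\omega_U$ and $\omega_V$ are not mutually singular, we can find two paths with this property, one in $U$ and one in $V$, which end at the same point $x$, where $x$ is not a critical point of $f^k$. Their images under $\phi^{-1}\circ f^k$ then end at the same point $\theta\in T_0$, and so they both meet all small circular crosscuts centred at $\theta$. Thus their images under $f^k$ can be joined in $W$ by arcs arbitrarily close to $f^k(x)$. On applying the local inverse of $f^k$, we obtain an arc in $F(f)$ from $U$ to $V$, which is a contradiction.

{\it Part~(b).}\quad Suppose that $J(f)$ is not an arc of a circle. Choose $k$ so that $W=f^k(\psi(\D))$ is periodic. Then $W$ is simply connected, and $f^k\circ\psi=\phi\circ B_0$, where $B_0$ is a finite Blaschke product. By Lemma~\ref{sides}, $\phi^*$ is injective on a set $T_0$ of full measure. If $\theta$ and $\theta'$ are distinct points of $B_0^{-1}(T_0)$ with $\psi^*(\theta)=\psi^*(\theta')=x$, then $B_0(\theta)=B_0(\theta')$. As in \eqref{crit}, it follows that $x$ is one of the finitely many critical points of $f^k$. Hence $\psi^*$ is injective on $B_0^{-1}(T_0)$, apart from a null set.
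\end{proof}

\section{Proof of Theorem~\ref{Thm3}}

For part~(a) we use a stronger form of the blowing up property (see \cite{Ber93}): if $f$ is entire and an open set $N$ meets $J(f)$, then $f^n(N)$ contains any given compact set of non-exceptional points in $\C$, for all large $n$.

\begin{proof}[Proof of Theorem~\ref{Thm3} part~(a)]
Note first that all $U_n$ and $V_n$ are simply connected. For if $f$ has a multiply connected Fatou component, then all its Fatou components are bounded \cite{Bak84}, so $U_n$ and $V_n$ are proper images of $U$ and $V$.

Suppose that distinct points $x,y\in\C$ are accessible from both $U$ and $V$. Then there is a Jordan curve $\gamma$ made up of a crosscut of $U$ and a crosscut of $V$, each with endpoints $x$ and $y$. The interior of $\gamma$ meets both $U$ and $V$, so it contains three disjoint discs which meet $J(f)$. For large $n$, the image of each disc under $f^n$ contains three given non-exceptional points of $J(f)$. One of these points, $w$ say, is different from $x_n=f^n(x)$ and $y_n=f^n(y)$, and so does not lie on $f^n(\gamma)$. By the argument principle,
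\begin{equation}\label{wind}
f^n\circ\gamma\text{ winds at least three times round }w.
\end{equation}

Let $\phi:\D\to U_n$ be conformal. The first half of $f^n\circ\gamma$ is a path in $U_n$ from $x_n$ to $y_n$, and its preimage under $\phi$ has two endpoints on $\partial\D$, which may coincide. The function $\log(\phi-w)$ is univalent, so its limits along this preimage are equal to its radial limits at the endpoints. We can therefore replace this half of $f^n\circ\gamma$ by the images of two radii, without changing the winding number. We do the same in $V_n$, using the same conformal map if $U_n=V_n$.

If $U_n\ne V_n$ and $x_n\ne y_n$, then the four arcs obtained form a Jordan curve. Otherwise they form two pairs, and each pair either cancels or forms a Jordan curve. So the winding number is at most~2, which contradicts \eqref{wind}.

The last statement follows, because harmonic measure has no atoms and is carried by the accessible boundary points.
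\end{proof}

The function in part~(b) is a product of the type introduced by Baker \cite{Bak76}. Multiply connected wandering domains with rectifiable boundary curves were found by Bishop \cite{Bis18} and Baumgartner \cite{Bau}, and we obtain our curves in a similar way. To estimate their harmonic measure we use a limit of the kind studied by Bergweiler, Rippon and Stallard \cite{BRS}.

\begin{proof}[Proof of Theorem~\ref{Thm3} part~(b)]
Put $R_1=8$ and define
\[
a_n=2^{-n}R_n,\quad R_{n+1}=\frac{R_n^{n+2}}{a_1\cdots a_n}\quad\text{and}\quad f(z)=z^2\prod_{n=1}^\infty\Bigl(1+\frac z{a_n}\Bigr).
\]
The numbers $L_n=\log(R_{n+1}/R_n)$ satisfy
\begin{equation}\label{L}
L_1=\log16\quad\text{and}\quad L_{n+1}=(n+2)L_n+(n+1)\log2,
\end{equation}
so $L_n\ge n!$ and $f$ is entire. Also,
\begin{equation}\label{prod}
f(z)=R_{n+1}\Bigl(\frac z{R_n}\Bigr)^{n+2}\prod_{j\le n}\Bigl(1+\frac{a_j}z\Bigr)\prod_{j>n}\Bigl(1+\frac z{a_j}\Bigr).
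\end{equation}
We assume from now on that $n$ is large. By \eqref{prod},
\[
F_n(w)=\log\frac{f(R_ne^w)}{R_{n+1}}=(n+2)w+O(2^{-n}),\quad\text{for }|\re w|\le2,
\]
where the error term has period $2\pi i$. So $F_n'=n+2+O(2^{-n})$ on the strip $\Sigma=\{|\re w|\le1\}$. Thus $F_n$ is injective on $\Sigma$, and $F_n(\Sigma)\supset\{|\re w|\le n+1\}$.

The curves $F_n^{-1}\circ\cdots\circ F_{n+k}^{-1}(i\R)$ have period $2\pi i$, and their tangents make angles $O(2^{-n})$ with the vertical, uniformly in $k$. Since the inverse branches are strong contractions, these curves converge to a Lipschitz graph $\Gamma_n$ over the imaginary axis. This graph consists of those points of $\Sigma$ whose successive images under $F_n,F_{n+1},\dots$ all lie in $\Sigma$. So $\gamma_n=R_n\exp\Gamma_n$ is a rectifiable Jordan curve, and $f(\gamma_n)=\gamma_{n+1}$.

Any neighbourhood of a point of $\gamma_n$ has an iterated image which contains the annulus $R_m\exp\Sigma$, for some $m$. The next image contains $-a_{m+1}$, which is mapped to the fixed point~0. Since the orbits of points of $\gamma_n$ tend to $\infty$, we have $\gamma_n\subset J(f)$.

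Let $A_n$ be the domain between $\gamma_n$ and the circle $\{|z|=a_{n+1}/2\}$. We have
\begin{equation}\label{upper}
|f(z)|\le f(R_{n+1}/e)\le2e^{-(n+3)}R_{n+2}<a_{n+2}/2,\quad\text{for }|z|\le R_{n+1}/e.
\end{equation}
Moreover, $f(z)$ lies outside $\gamma_{n+1}$, for $z\in A_n$. This follows from the injectivity of $F_n$ if $|z|\le eR_n$, and otherwise \eqref{prod} gives $|f(z)|\ge\frac13e^{n+2}R_{n+1}$. Hence $f(A_n)\subset A_{n+1}$. So $A_n$ lies in a multiply connected wandering domain $V_n$, which lies between $\gamma_n$ and $\gamma_{n+1}$, and $f(V_n)\subset V_{n+1}$.

We claim that $\omega_{V_n}(\gamma_{n+1})>0$. The functions
\[
u_k=\frac1{L_{n+k}}\log\frac{|f^k|}{R_{n+k}},\quad k\ge0,
\]
are harmonic and uniformly bounded on $\overline{V_n}$, and $u_k\to1$ on $\gamma_{n+1}$. Suppose that $\zeta\in\partial V_n\setminus\gamma_{n+1}$. Then $|f^k(\zeta)|<R_{n+k+1}/e$, for some $k$. The point $f^{k+1}(\zeta)$ is in $\partial V_{n+k+1}$, and so not in $A_{n+k+1}$. By \eqref{upper}, it lies on $\gamma_{n+k+1}$, and it follows that $u_k(\zeta)\to0$ as $k\to\infty$. By bounded convergence,
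\[
\omega_{V_n}^z(\gamma_{n+1})=\lim_{k\to\infty}u_k(z),\quad\text{for }z\in V_n.
\]
Take $z=e^2R_n$. Its orbit is positive, so the products in \eqref{prod} are greater than~1 along this orbit. Hence, by \eqref{L},
\[
u_0(z)>0\quad\text{and}\quad u_{k+1}(z)\ge\frac{u_k(z)}{1+1/L_{n+k}},\quad\text{for }k\ge0.
\]
Since $\sum1/L_m<\infty$, the claim follows.

On $\gamma_{n+1}$, the measure $\omega_{V_n}$ is dominated by the harmonic measure of the interior of $\gamma_{n+1}$, whereas $\omega_{V_{n+1}}$ dominates the harmonic measure of $A_{n+1}$. By the theorem of F.~and M.~Riesz \cite[Chapter~VI]{GM}, both of these comparison measures are equivalent to length on $\gamma_{n+1}$. So the restriction of $\omega_{V_n}$ to $\gamma_{n+1}$ is a non-zero measure which is absolutely continuous with respect to $\omega_{V_{n+1}}$, as required.
\end{proof}

\end{document}
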